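\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\def\PP{{\mathbb P}}\def\ZZ{{\mathbb Z}}\def\CC{{\mathbb C}}\def\RR{{\mathbb R}}
\def\lg{{\mathfrak g}}\def\lt{{\mathfrak t}}\def\lk{{\mathfrak k}}
\def\gout{{\mathfrak g}_{\rm out}}
\def\bG{{\bar G}}
\def\La{{\mathfrak L}}\def\Co{{\mathfrak C}}
\def\Mi{{\mathcal M}}\def\Ki{{\mathcal K}}\def\Qi{{\mathcal Q}}\def\Ei{{\mathcal E}}
\def\bj{{\mathbf j}}\def\sd{{\mathsf d}}\def\eps{\varepsilon}
\def\longto{\longrightarrow}
\DeclareMathOperator{\Res}{Res}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}

\begin{document}
\title{A necessary and sufficient form of the PRV theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply laced complex simple group. The PRV theorem and its
generalizations exhibit some of the components of a tensor product of irreducible
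$G$-modules. We prove a criterion which contains the PRV theorem and detects all of
them: $V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$ has a non-zero invariant if
and only if there is a Fuchsian system with trivial monodromy whose residues are
conjugate to $\lambda_1,\dots,\lambda_n$. The weights are neither stretched nor
shifted. The main step is to show that one explicit invariant is non-zero as soon
as any invariant is. We give three applications: to homomorphisms between simply
laced groups, to symmetric and exterior squares, and to the shape of the set of
components.
\end{abstract}

\section{Introduction}

\subsection{The PRV theorem}

Let $G$ be a simply connected complex simple group of type $A$, $D$ or $E$, with
Lie algebra $\lg$, Cartan subalgebra $\lt$ and Weyl group $W$. Let $V(\lambda)$
denote the irreducible $G$-module with extremal weight $\lambda$. The following
statement was conjectured by Parthasarathy, Ranga Rao and Varadarajan and proved
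by S.~Kumar \cite{Ku88} and O.~Mathieu \cite{Ma}.

\bigskip
\noindent{\it The PRV theorem.}
If $w_1\lambda_1+w_2\lambda_2+w_3\lambda_3=0$ for some $w_i\in W$, then
$V(\lambda_1)\otimes V(\lambda_2)\otimes V(\lambda_3)$ has a non-zero invariant.

\bigskip
Montagard, Pasquier and Ressayre \cite{MPR,MPR2} looked for other components that
occur for the same reason, and found some by moving along simple roots. In
general, these families are a small part of the tensor product.

Identify $\lt^*$ with $\lt$ by the invariant form $(\,,)$ for which the roots have
square length $2$. The weights then become the one parameter subgroups of the
maximal torus of the adjoint group $\bG\subset{\rm GL}(\lg)$. Given distinct points
$z_1,\dots,z_n\in\CC$, consider a {\it Fuchsian system}
\begin{equation}\label{eq:fuchs}
\frac{dY}{dz}=\Big(\sum_{i=1}^n\frac{A_i}{z-z_i}\Big)Y,
\qquad A_i\in\lg,\qquad A_1+\cdots+A_n=0,
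\end{equation}
where $Y$ takes values in $\bG$. Its monodromy is trivial exactly when its
solutions are rational. The hypothesis of the PRV theorem provides such a system:
take $A_i=w_i\lambda_i$ and $Y=\prod_i(z-z_i)^{A_i}$. Here the residues commute.

\bigskip\noindent
{\bf Question.} Which tensor products does one get if the residues are not
required to commute?

\subsection{A criterion and three consequences}

One gets exactly those that have an invariant.

\begin{theo}\label{th:main}
Let $\lambda_1,\dots,\lambda_n$ be dominant weights, with $n\geq3$. The following
are equivalent:
\begin{enumerate}
\item\label{m:inv} $\big(V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)\big)^G\neq0$;
\item\label{m:fuchs} for some distinct points $z_i$, there exist
$A_i\in G\cdot\lambda_i$ such that the system~\eqref{eq:fuchs} has trivial monodromy.
\end{enumerate}
In this case, any points in general position can be used; for $n=3$, any distinct
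points can be used.
\end{theo}

The second condition is preserved by homomorphisms. For a connected reductive group
$H$ and a one parameter subgroup $\lambda$ of $H$, let $V_{H^\vee}(\lambda)$ denote
the corresponding irreducible module of the Langlands dual group. We call $H$
simply laced if all its simple factors are; tori are allowed.

\begin{theo}\label{th:transfer}
Let $\phi:H_1\longto H_2$ be any homomorphism of simply laced connected reductive
groups, and let $\lambda_1,\dots,\lambda_n$ be one parameter subgroups of $H_1$. If
$\bigotimes_iV_{H_1^\vee}(\lambda_i)$ has a non-zero invariant, then so has
$\bigotimes_iV_{H_2^\vee}(\phi\circ\lambda_i)$.
\end{theo}

This answers, for simply laced groups, a question on the transfer of invariants
that goes back to Belkale and Kumar (see \cite[Section~10]{Ku14} and the appendix
to \cite{Ki}). When $H_1$ is a torus, we recover the PRV theorem. The next case
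removes, in simply laced type, the assumption that the roots are simple from the
constructions of \cite{MPR,MPR2}.

\begin{coro}\label{cor:roots}
Let $\lambda,\mu$ be weights, not necessarily dominant, and let
$\beta_1,\dots,\beta_s$ be pairwise orthogonal roots. If the integers $k_l$ satisfy
$0\leq k_l\leq\min\{(\lambda,\beta_l),(\mu,\beta_l)\}$, then
$V(\lambda+\mu-\sum_lk_l\beta_l)$ is a submodule of $V(\lambda)\otimes V(\mu)$.
\end{coro}

The other two consequences concern all the components of a tensor product.

\begin{theo}\label{th:square}
Let $\lambda,\nu$ be dominant weights such that $V(\nu)$ occurs in
$V(\lambda)\otimes V(\lambda)$. Then $V(\nu)$ occurs in $S^2V(\lambda)$ if
$\frac12|2\lambda-\nu|^2$ is even, and in $\Lambda^2V(\lambda)$ if it is odd.
\end{theo}

An {\it alcove} is a connected component of the complement in $\lt_\RR$ of the
hyperplanes $(\alpha,x)=m$, where $\alpha$ is a root and $m\in\ZZ$.

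\begin{theo}\label{th:alcove}
Let $\Sigma$ be the set of all extremal weights of all irreducible components of
$V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$, with $n\geq2$. Every point of an
alcove has a unique nearest point in $\Sigma$, and this nearest point depends only
on the alcove.
\end{theo}

In other words, $\Sigma$ is a Coxeter matroid for the affine Weyl group. In
particular, any two highest weights of components are joined by a chain of such
highest weights in which each step is a multiple of a root.

\subsection{About proofs}

Each $V(\lambda)$ embeds in a level one module of the affine Lie algebra of $\lg$.
At level one there is a single conformal block $\Psi$, and it restricts to an
invariant linear form on $\bigotimes V(\lambda_i)$. This form is non-zero if and
only if condition~\ref{m:fuchs} of Theorem~\ref{th:main} holds. This is an instance
of the known relation between conformal blocks and theta functions \cite{KNR}; we
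include a short direct proof.

The difficulty is to show that this one invariant is non-zero whenever some
invariant is. For $n=3$, its values are iterated residues of the master function of
Schechtman and Varchenko \cite{SV}. We recognize linear combinations of these
residues as Segre numbers on Nakajima's Lagrangian quiver varieties. The irreducible
components that count the tensor multiplicity give degrees of projective
varieties, so they give positive numbers.

The operators and the triangularity argument of Section~\ref{sec:pos} are those of
Lusztig and Nakajima \cite{Lu,Na98}, and residue formulas for such operators are
familiar from shuffle algebras (see \cite{YZ}). The closest earlier work that we
know is in type $A$, where level one correlators are identified with equivariant
classes of orbital varieties \cite{RTVZ} and of tensor product varieties \cite{ZJ}.
In type $A$, non-vanishing is also known to be equivalent to the non-vanishing of
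a generic determinant \cite{DW}, or to a generic transversality \cite{Be}.
Finally, the Gaudin model relates tensor invariants to opers with trivial monodromy
\cite{MTV,Ry}. These opers have exponents $\lambda_i+\rho$ and live on a non-trivial
bundle. Unlike~\eqref{eq:fuchs}, they cannot be pushed forward along an arbitrary
homomorphism.

\subsection{Link with the saturation problem}

Let $K$ be a maximal compact subgroup of $G$ whose Lie algebra contains
$\sqrt{-1}\,\lt_\RR$. It is classical that $\bigotimes V(N\lambda_i)$ has a non-zero
invariant for some $N>0$ if and only if there exist $A_i\in K\cdot\lambda_i$ with
sum zero (see \cite{Ku14}). Theorem~\ref{th:main} is the counterpart of this
statement for $N=1$.

Kapovich and Millson \cite{KM} conjectured that one can always take $N=1$ when
$\sum\lambda_i$ lies in the root lattice. This is a theorem of Knutson and Tao
\cite{KT} in type $A$, and a proof in type $D$ has recently been posted \cite{OAI}.
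We use neither result, and we do not prove the conjecture in type $E$.
Theorem~\ref{th:main} makes it equivalent to a statement without representations:
if $\sum\lambda_i$ lies in the root lattice and $\sum A_i=0$ has a solution in the
compact orbits, then it has a solution with trivial monodromy in the complex orbits.

\section{Fuchsian systems and invariants}

\subsection{Setting}\label{sec:setting}

Let $Q\subset P$ be the root and weight lattices, $(\alpha_j)_{j\in J}$ the simple
roots and $e_\alpha$ root vectors. Set $f_j=e_{-\alpha_j}$. For $\gamma\in P$, the
element $t^\gamma$ of $\bG$ multiplies $e_\alpha$ by $t^{(\alpha,\gamma)}$.

Fix distinct points $z_1,\dots,z_n$ and set $t_i=z-z_i$. Let $g_i\in G$ and
$\gamma_i\in P$. A {\it trivialization} of the family $(g_i,\gamma_i)$ is a rational
map $Y$ from $\PP^1$ to $\bG$, regular outside the $z_i$, such that
$$
Y\,g_i\,t_i^{-\gamma_i}\quad\text{is regular at }z_i\text{ for all }i.
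$$
It is a trivialization of the $\bG$-bundle with transition functions
$g_it_i^{-\gamma_i}$. Since triviality of bundles on $\PP^1$ is an open condition,
the existence of $Y$ is a Zariski open condition on the $z_i$ and the $g_i$. It is
unchanged if we use other local coordinates, if we replace every $g_i$ by $gg_i$, or
if we replace one pair $(g_i,\gamma_i)$ by $(g_i\dot w^{-1},w\gamma_i)$ with $w\in W$.

\begin{lemma}\label{lem:fuchs}
There is a system~\eqref{eq:fuchs} with $A_i\in G\cdot\gamma_i$ and trivial
monodromy if and only if $(g_i,\gamma_i)$ has a trivialization for some $g_i\in G$.
\end{lemma}

\begin{proof}
If $Y=h_it_i^{\gamma_i}g_i^{-1}$ with $h_i$ regular at $z_i$, the form $dY\,Y^{-1}$
has at most a simple pole at $z_i$, with residue $h_i(z_i)\cdot\gamma_i$. It has no
other pole, so $Y$ solves a system~\eqref{eq:fuchs}.

Conversely, we use the normal form at a Fuchsian singularity \cite{BV}, which holds
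for any connected reductive group. A holomorphic gauge transformation $h_i$ at
$z_i$ brings the coefficient of the system to
$t_i^{-1}(\gamma_i+\sum_{k\geq1}N_kt_i^k)$, with $[\gamma_i,N_k]=kN_k$. So a solution
has the form $h_i\,t_i^{\gamma_i}\exp(N\log t_i)\,g_i^{-1}$, where $N=\sum N_k$ is
nilpotent. If the monodromy is trivial, then $N=0$ and the solution is a
trivialization.
\end{proof}

\subsection{Level one modules}\label{sec:level}

Let $\hat\lg=\lg((t))\oplus\CC$ be the affine Lie algebra. Its irreducible integrable
modules of level one are the modules $L_c$, for $c\in P/Q$. We recall their weights
\cite[\S12.6]{Kac}. The module $L_c$ is graded by an operator $\sd$, the energy, with
$[\sd,xt^m]=-m\,xt^m$. Its $\lt$-weights are the $\gamma\in c$. The energies in weight
$\gamma$ lie in $\frac12|\gamma|^2+\ZZ_{\geq0}$, and the space of weight $\gamma$ and
energy $\frac12|\gamma|^2$ is a line $\CC v_\gamma$. Hence $ht^mv_\gamma=0$ for
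$h\in\lt$ and $m>0$, and
\begin{equation}\label{eq:extremal}
e_\alpha t^m\,v_\gamma=0\ \text{ if }m\geq-(\alpha,\gamma),\qquad
e_\alpha t^{-(\alpha,\gamma)-1}\,v_\gamma\in\CC^*v_{\gamma+\alpha}.
\end{equation}
To see that the last vector is non-zero, apply $e_{-\alpha}t^{(\alpha,\gamma)+1}$ to
it.

We note two consequences. First, the subalgebra $\lk_\gamma=t^{-\gamma}\cdot\lg[[t]]$
acts on $v_\gamma$ by scalars:
\begin{equation}\label{eq:scalar}
\xi\,v_\gamma=\Big(\Res\,(\xi,\gamma)\frac{dt}t\Big)v_\gamma\qquad(\xi\in\lk_\gamma).
\end{equation}
Second, if $\lambda$ is dominant, $v_\lambda$ is a highest weight vector for $\lg$.
We identify $V(\lambda)$ with the $G$-module that it generates. This module has
energy $\frac12|\lambda|^2$ and contains all the $v_{w\lambda}$.

Let $\gout$ be the Lie algebra of regular maps from $\PP^1\setminus\{z_1,\dots,z_n\}$
to $\lg$. It acts on $L=L_{c_1}\otimes\cdots\otimes L_{c_n}$ through its expansions
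in the $t_i$. We use the following standard fact.

\medskip\noindent
{\it If $c_1+\cdots+c_n=0$, there is a non-zero $\gout$-invariant linear form $\Psi$
on $L$, and it is unique up to a scalar.}

\medskip\noindent
Indeed, the level one fusion ring is the group ring of $P/Q$ (see
\cite[Section~5]{Fa}). Explicitly, $\Psi$ is the correlation function of lattice
vertex operators \cite{FK,DL}. Since $\gout$ contains $\lg$, the form $\Psi$ is
$G$-invariant.

\subsection{The statement}

Let $\lambda,\mu,\nu$ be dominant weights such that $\beta=\lambda+\mu-\nu$ is a sum
of simple roots. Write $\lambda(j)=(\lambda,\alpha_j)$ and $\mu(j)=(\mu,\alpha_j)$. A
{\it word of weight $\beta$} is a sequence $\bj=(j_1,\dots,j_k)$ with
$\sum_a\alpha_{j_a}=\beta$. Set
$$
\Phi_\bj=\prod_{a=1}^kx_a^{-\mu(j_a)}\prod_{a<b}(x_b-x_a)^{(\alpha_{j_a},\alpha_{j_b})},
\qquad
R(\bj)=\Big[\Phi_\bj\prod_{a=1}^k(1-x_a)^{-\lambda(j_a)}\Big].
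$$
Here the brackets denote the coefficient of $(x_1\cdots x_k)^{-1}$ in the Laurent
expansion on $0<|x_1|<\cdots<|x_k|<1$. Equivalently, one takes the residue at
$x_1=0$, then at $x_2=0$, and so on. For the empty word, $R=1$.

Here is a more precise version of Theorem~\ref{th:main} for three factors.

\begin{theo}\label{th:three}
Fix any three distinct points. The following are equivalent:
\begin{enumerate}
\item\label{t:occ} $V(\nu)$ is a submodule of $V(\lambda)\otimes V(\mu)$;
\item\label{t:res} $R(\bj)\neq0$ for some word $\bj$ of weight $\beta$;
\item\label{t:psi} $\Psi$ is non-zero on $V(\lambda)\otimes V(\mu)\otimes V(-\nu)$;
\item\label{t:fuchs} there is a system~\eqref{eq:fuchs} with trivial monodromy whose
residues are conjugate to $\lambda$, $\mu$ and $-\nu$.
\end{enumerate}
\end{theo}

Since $V(-\nu)=V(\nu)^*$, condition~\ref{t:psi} implies condition~\ref{t:occ}. In the
rest of this section, we prove that condition~\ref{t:psi} is equivalent to
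condition~\ref{t:fuchs} and follows from condition~\ref{t:res}. The remaining
implication is the subject of Section~\ref{sec:pos}.

\subsection{The zeros of $\Psi$}

\begin{lemma}\label{lem:zeros}
Let $\gamma_i\in P$ with $\sum\gamma_i\in Q$, let $g_i\in G$, and set
$v=g_1v_{\gamma_1}\otimes\cdots\otimes g_nv_{\gamma_n}$. Then $\Psi(v)\neq0$ if and
only if $(g_i,\gamma_i)$ has a trivialization.
\end{lemma}

\begin{proof}
Set $\lk_i=g_i\cdot\lk_{\gamma_i}\subset\lg((t_i))$. Assume that $Y$ is a
trivialization. By partial fractions,
$\bigoplus_i\lg((t_i))=\gout+\bigoplus_i\lg[[t_i]]$. Applying $Y^{-1}$, we obtain
$$
\bigoplus_i\lg((t_i))=\gout+\bigoplus_i\lk_i.
$$
The $\lk_i$ and the center act on $v$ by scalars, and $L$ is irreducible under the
central extension of the left side. By the Poincar\'e--Birkhoff--Witt theorem,
$L=U(\gout)v$. Since $\Psi$ is invariant and non-zero, $\Psi(v)\neq0$.

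Conversely, assume that $\Psi(v)\neq0$. The linear form
$\xi\mapsto\Psi(\xi v)/\Psi(v)$ on $\bigoplus_i\lg((t_i))$ is continuous and vanishes
on $\gout$. By Serre duality, there is a $\lg$-valued rational form $B(z)dz$, regular
outside the $z_i$, such that
$$
\Psi(\xi v)/\Psi(v)=\sum_i\Res_{z_i}(\xi_i,B)\,dz .
$$
The lattice $\lk_i$ is its own orthogonal for the residue pairing. So
\eqref{eq:scalar} gives $B-t_i^{-1}g_i\cdot\gamma_i\in\lk_i$.

Let $Y$ be a multivalued $\bG$-valued solution of $Y'=YB$. For any branch of $Y$ near
$z_i$, the function $h=Yg_it_i^{-\gamma_i}$ satisfies
$$
h^{-1}h'=t_i^{\gamma_i}g_i^{-1}\cdot\big(B-t_i^{-1}g_i\cdot\gamma_i\big)\in\lg[[t_i]].
$$
This equation has no singularity at $z_i$, so $h$ extends holomorphically to $z_i$,
with values in $\bG$. Thus all local monodromies are trivial. It follows that $Y$ is
single valued and meromorphic on $\PP^1$, and it is a trivialization.
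\end{proof}

The vectors $gv_\lambda$ span $V(\lambda)$. Hence Lemmas~\ref{lem:fuchs}
and~\ref{lem:zeros} show that conditions~\ref{t:psi} and~\ref{t:fuchs} of
Theorem~\ref{th:three} are equivalent. Taking $Y=\prod t_i^{\gamma_i}$, we also get
\begin{equation}\label{eq:prv}
\Psi(v_{\gamma_1}\otimes\cdots\otimes v_{\gamma_n})\neq0
\qquad\text{if }\gamma_1+\cdots+\gamma_n=0,
\end{equation}
which already proves the PRV theorem for $G$.

\subsection{A residue formula}

\begin{lemma}\label{lem:residue}
For each word $\bj$ of weight $\beta$, there is a constant $\kappa\neq0$ such that
$$
\Psi\big(v_\lambda\otimes f_{j_k}\cdots f_{j_1}v_\mu\otimes v_{-\nu}\big)=\kappa\,R(\bj).
$$
\end{lemma}

\begin{proof}
We use the correlation forms of currents \cite[\S2.4]{TUY}. For $u_a\in\lg$ and
$v\in L$, the form $\langle u_1(y_1)\cdots u_k(y_k)\,v\rangle$ is a rational section
of $(\Omega^1)^{\boxtimes k}$ on $(\PP^1)^k$, equal to $\Psi(v)$ for $k=0$, with the
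following properties.
\begin{itemize}
\item It is symmetric in the pairs $(u_a,y_a)$. Its poles lie on the divisors
$y_a=z_i$ and $y_a=y_b$.
\item Its expansion in $y_1$ at $z_i$ is
$\sum_m\langle u_2(y_2)\cdots u_k(y_k)\,(u_1t_i^m)v\rangle\,t_i^{-m-1}dt_i$.
\item If $(u_a,u_b)=0$, it has at most a simple pole on $y_a=y_b$. If moreover
$[u_a,u_b]=0$, it has none.
\end{itemize}
Let $\omega$ be this form for $u_a=f_{j_a}$ and
$v=v_\lambda\otimes v_\mu\otimes v_{-\nu}$. By \eqref{eq:extremal}, its orders along
$y_a=z_1$, $z_2$ and $z_3$ are at least $-\lambda(j_a)$, $-\mu(j_a)$ and
$(\nu,\alpha_{j_a})$. Its order along $y_a=y_b$ is at least
$(\alpha_{j_a},\alpha_{j_b})$. For $j_a\neq j_b$, this is the third property. For
$j_a=j_b=j$, the square of the current $\sum_m(f_jt^m)y^{-m-1}$ is zero at level one
\cite{FK}. So $\omega$ vanishes on the diagonal, and by symmetry it vanishes there to
order at least two.

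For a fixed $a$, these lower bounds add up to
$-(\beta,\alpha_{j_a})+(\beta-\alpha_{j_a},\alpha_{j_a})=-2$, the degree of
$\Omega^1$. Let $x$ be the coordinate on $\PP^1$ with values $1,0,\infty$ at
$z_1,z_2,z_3$. The form
$$
\omega_0=\Phi_\bj\prod_a(1-x_a)^{-\lambda(j_a)}\,dx_1\cdots dx_k
$$
therefore has exactly the above orders, and no other zero or pole. So
$\omega/\omega_0$ is regular on $(\PP^1)^k$, hence is a constant $\kappa$.

Expand $\omega$ at $z_2$ successively in $y_1,\dots,y_k$. By \eqref{eq:extremal}, one
of the coefficients is a non-zero multiple of
$\Psi(v_\lambda\otimes v_{\mu-\beta}\otimes v_{-\nu})$, which is non-zero by
\eqref{eq:prv}. Thus $\kappa\neq0$. Taking the successive residues at $z_2$ instead,
we obtain the formula.
\end{proof}

So condition~\ref{t:res} of Theorem~\ref{th:three} implies condition~\ref{t:psi}.

\section{Non-vanishing of the residues}\label{sec:pos}

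This section is devoted to the following result and to the end of the proof of
Theorem~\ref{th:main}.

\begin{prop}\label{prop:pos}
If $V(\nu)$ is a submodule of $V(\lambda)\otimes V(\mu)$, then $R(\bj)\neq0$ for some
word $\bj$ of weight $\lambda+\mu-\nu$.
\end{prop}

\subsection{Quiver varieties}

Let $\Pi$ be the preprojective algebra of the Dynkin diagram of $G$. It is finite
dimensional, and its simple modules are the one dimensional modules $S_j$, $j\in J$.
Fix a $J$-graded vector space $D$ with $\dim D_j=\mu(j)$, and let $\Pi D$ be the
projective module generated by $D$. For $\beta=\sum b_j\alpha_j$, let $\La(\beta)$ be
the projective variety of quotient modules $M$ of $\Pi D$ with $\dim M_j=b_j$. It
carries tautological bundles $\Mi_j$, which are quotients of trivial bundles. Up to
transposing all maps, it is Nakajima's Lagrangian quiver variety \cite{Na94}.

Let $\eps_j(M)$ be the multiplicity of $S_j$ in the socle of $M$. It is upper
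semicontinuous. For an irreducible component $C$ of $\La(\beta)$, let $\eps_j(C)$ be
its generic value.

By a theorem of Saito \cite{Sa}, the irreducible components of the $\La(\beta)$ form
the crystal of $V(\mu)$, with weights $\mu-\beta$ and with these functions $\eps_j$.
The tensor product rule for crystals \cite{Kas} then gives:

\medskip\noindent
{\it The multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\mu)$ is the number of
irreducible components $C$ of $\La(\lambda+\mu-\nu)$ such that
$\eps_j(C)\leq\lambda(j)$ for all $j$.}

\subsection{Hecke operators}

Fix $j$, and write $i\sim j$ if $i$ is adjacent to $j$. For $M\in\La(\beta)$, the
arrows of the quiver and the map $D_j\to M_j$ give maps
$$
M_j\xrightarrow{\ \rm out\ }\widetilde M_j=D_j\oplus\bigoplus_{i\sim j}M_i
\xrightarrow{\ \rm in\ }M_j .
$$
The component of ${\rm out}$ in $D_j$ is zero, and the signs are chosen so that the
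preprojective relation at $j$ reads ${\rm in}\circ{\rm out}=0$. The kernel of
${\rm out}$ has dimension $\eps_j(M)$. The map ${\rm in}$ is surjective, because $D$
generates $M$. So its kernels $K_j$ form a vector bundle $\Ki_j$, of rank
$b_j+(\mu-\beta,\alpha_j)$, and we have a morphism ${\rm out}:\Mi_j\to\Ki_j$.

Let $r>0$. The points $M'\in\La(\beta+r\alpha_j)$ through which $\Pi D\to M$ factors
correspond to the subspaces $K'$ of codimension $r$ in $K_j$ that contain the image of
${\rm out}$. Indeed, one has $M'_j=\widetilde M_j/K'$ and $M'_i=M_i$ for $i\neq j$,
and the map ${\rm out}$ of $M'$ is that of $M$ composed with $M'_j\to M_j$. In
particular,
\begin{equation}\label{eq:eps}
\eps_j(M')=\eps_j(M)+r.
\end{equation}

Let $p:{\rm Gr}\to\La(\beta)$ be the Grassmann bundle of rank $r$ quotients of
$\Ki_j$, with universal quotient $\Qi$. The pairs $(M,M')$ form the zero scheme $\Co$
of the section of ${\rm Hom}(p^*\Mi_j,\Qi)$ induced by ${\rm out}$. We have a proper
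map $q:\Co\to\La(\beta+r\alpha_j)$ and an exact sequence
$0\to\Qi\to q^*\Mi_j\to p^*\Mi_j\to0$ on $\Co$. On Chow groups, set
$$
F_j^{(r)}=q_*\circ e_{\rm loc}\circ p^*\,:\,A_*(\La(\beta))\longto A_*(\La(\beta+r\alpha_j)),
$$
where $e_{\rm loc}:A_*({\rm Gr})\to A_*(\Co)$ is the top Chern class localized by this
section \cite[\S14.1]{Fu}. This operator raises dimensions by
$$
r\big((\mu-\beta,\alpha_j)-r\big)=d(\beta+r\alpha_j)-d(\beta),
\qquad\text{where }d(\beta)=(\mu,\beta)-\tfrac12(\beta,\beta).
$$
The variety $\La(0)$ is a point. A {\it monomial class} is a class
$F^{(r_s)}_{i_s}\cdots F^{(r_1)}_{i_1}[\La(0)]$. Its word consists of $r_1$ letters
$i_1$, then $r_2$ letters $i_2$, and so on.

\begin{lemma}\label{lem:span}
Every irreducible component $C$ of $\La(\beta)$ has dimension $d(\beta)$, and $[C]$ is
a linear combination of monomial classes.
\end{lemma}

\begin{proof}
We use induction on the height of $\beta$, and assume $\beta\neq0$. For $r>0$, let
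$\La_{j,r}\subset\La(\beta)$ be the locus where $\eps_j=r$. Let
$U\subset\La(\beta-r\alpha_j)$ be the open set where $\eps_j=0$, and consider the
correspondence $\Co$ between $\La(\beta-r\alpha_j)$ and $\La(\beta)$.

Over $U$, the map ${\rm out}$ is injective on each fiber. So the part $\Co_U$ of $\Co$
over $U$ is the Grassmann bundle of rank $r$ quotients of its cokernel, and it has
the expected codimension in ${\rm Gr}$. By induction, $\Co_U$ is empty or of pure
dimension $d(\beta)$. By \eqref{eq:eps}, $\Co_U=q^{-1}(\La_{j,r})$. The map
$\Co_U\to\La_{j,r}$ is bijective, since $M$ has to be the quotient of $M'$ by the
$S_j$-part of its socle. A non-zero module has a non-zero socle, so the $\La_{j,r}$
cover $\La(\beta)$. This proves the first assertion.

Now choose $j$ with $r=\eps_j(C)>0$. Then $C$ is the closure of the image of the part
of $\Co_U$ lying over some irreducible component $C'$ of $\La(\beta-r\alpha_j)$. The
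class $e_{\rm loc}\,p^*[C']$ restricts on $\Co_U$ to the class of this part. Hence
$F_j^{(r)}[C']-[C]$ is represented by a cycle of dimension $d(\beta)$ supported where
$\eps_j>r$. Such a cycle is a combination of components $C''$ with $\eps_j(C'')>r$. We
conclude by descending induction on $r$, with $j$ fixed.
\end{proof}

Given a word $\bj$ of weight $\beta$, view the variables $x_a$ with $j_a=j$ as the
Chern roots of $\Mi_j$. A polynomial $f$ that is symmetric in each of these groups of
variables then defines a characteristic class on $\La(\beta)$.

\begin{lemma}\label{lem:integral}
Let $\zeta$ be a monomial class, with word $\bj$ and exponents $r_1,\dots,r_s$. For
every such $f$,
$$
\int_\zeta f=\frac{\pm1}{r_1!\cdots r_s!}\,\big[f\,\Phi_\bj\big],
$$
with a sign independent of $f$.
\end{lemma}

\begin{proof}
This is clear for $s=0$. Assume it for $\zeta\in A_*(\La(\beta))$, and consider
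$F_j^{(r)}\zeta$. Let $y_1,\dots,y_r$ be the Chern roots of $\Qi$, and $\kappa_l$ those
of $\Ki_j$. For a symmetric polynomial $g$, the Gysin formula for a Grassmann bundle is
$$
p_*\,g(y)=\sum_{|I|=r}\frac{g(\kappa_I)}{\prod_{l\in I,\,m\notin I}(\kappa_l-\kappa_m)}
=\frac1{r!}\left[\frac{g(y)\prod_{b\neq b'}(y_b-y_{b'})}{\prod_{b,l}(y_b-\kappa_l)}\right]_y .
$$
Here $[\ ]_y$ is the coefficient of $(y_1\cdots y_r)^{-1}$ in the expansion for large
$y$, and the second equality is the residue theorem. By the definition of $\Ki_j$,
$$
\prod_l(y-\kappa_l)=y^{\mu(j)}\prod_{j_a\sim j}(y-x_a)\prod_{j_a=j}(y-x_a)^{-1}.
$$
The top Chern class of ${\rm Hom}(p^*\Mi_j,\Qi)$ is $\prod_b\prod_{j_a=j}(y_b-x_a)$. By
the projection formula, we obtain
$\int_{F_j^{(r)}\zeta}f=\frac{\pm1}{r!}\int_\zeta\tilde f$, where
$$
\tilde f(x)=\Big[f(x,y)\prod_by_b^{-\mu(j)}\prod_{b<b'}(y_{b'}-y_b)^2
\prod_{a,b}(y_b-x_a)^{(\alpha_j,\alpha_{j_a})}\Big]_y .
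$$
This is a polynomial with the required symmetries. The factor next to $f$ is the
quotient of the function $\Phi$ of the new word by $\Phi_\bj$. It remains to apply the
induction hypothesis to $\tilde f$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}

\begin{proof}
Set $\beta=\lambda+\mu-\nu$. We may assume $\beta\neq0$. By hypothesis, there is a
component $C$ of $\La(\beta)$ with $\eps_j(C)\leq\lambda(j)$ for all $j$. Let $D'$ be
a graded space with $\dim D'_j=\lambda(j)$. Consider the vector bundle
$\Ei=\bigoplus_j{\rm Hom}(\Mi_j,D'_j)$. Its total Segre class is
$$
s(\Ei)=c(\Ei)^{-1}=\prod_a(1-x_a)^{-\lambda(j_a)} .
$$
The function $\Phi_\bj$ is homogeneous, so only one homogeneous component of this
series contributes to $R(\bj)$, and Lemma~\ref{lem:integral} applies. With
Lemma~\ref{lem:span}, it shows that $\int_Cs(\Ei)$ is a linear combination of the
$R(\bj)$. It is therefore enough to prove that $\int_Cs(\Ei)>0$.

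The bundle $\Ei$ is a subbundle of the trivial bundle whose fiber is the space $E$ of
graded linear maps from $\Pi D$ to $D'$. So there is a morphism
$$
\pi\,:\,\PP(\Ei_{|C})\longto\PP(E),
$$
where $\PP$ denotes the space of lines. By the definition of Segre classes
\cite[\S3.1]{Fu}, $\int_Cs(\Ei)$ is the top self-intersection number of
$\pi^*\mathcal O(1)$. It is positive if $\Ei\neq0$ and $\pi$ is generically finite.

A point of $\Ei$ is a pair $(M,u)$, where $u:M\to D'$ is a graded linear map. The pairs
such that $u$ is injective on the socle of $M$ form an open subset of $\Ei_{|C}$. It
is non-empty, by the choice of $C$; in particular $\Ei\neq0$. For such a pair,
$\ker u$ contains no non-zero submodule of $M$. Hence the kernel of $\Pi D\to M$ is
the largest submodule contained in the kernel of the composite map $\Pi D\to D'$. So
this composite map determines $(M,u)$. Thus $\pi$ is injective on a dense open subset,
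and the proposition follows.
\end{proof}

This completes the proof of Theorem~\ref{th:three}.

\subsection{Proof of Theorem~\ref{th:main}}

\begin{proof}
Assume condition~\ref{m:fuchs}. By Lemma~\ref{lem:fuchs}, some family $(g_i,\lambda_i)$
has a trivialization $Y$. On a small circle around $z_i$, the loop $Y$ has class
$\lambda_i$ in $\pi_1(\bG)=P/Q$. These circles bound a domain where $Y$ is regular,
so $\sum\lambda_i\in Q$. By Lemma~\ref{lem:zeros}, $\Psi$ restricts to a non-zero
invariant form on $\bigotimes V(\lambda_i)$. This gives condition~\ref{m:inv}.

We prove the converse by induction on $n$. The case $n=3$ is Theorem~\ref{th:three}.
For $n>3$, choose a dominant $\nu$ such that $V(\nu)$ occurs in
$V(\lambda_1)\otimes V(\lambda_2)$ and
$V(\nu)\otimes V(\lambda_3)\otimes\cdots\otimes V(\lambda_n)$ has a non-zero invariant.
Using Lemma~\ref{lem:fuchs} and the invariance properties of Section~\ref{sec:setting},
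we obtain
\begin{itemize}
\item a trivialization $Y_0$ of $(g_1,\lambda_1),(g_2,\lambda_2),(1,-\nu)$ at the points
$0,1,\infty$;
\item a trivialization $Y_\infty$ of $(1,\nu),(g_3,\lambda_3),\dots,(g_n,\lambda_n)$ at
some points $0,z_3,\dots,z_n$.
\end{itemize}
Write $Y_0=h_0(1/z)z^\nu$ near $\infty$ and $Y_\infty=h_\infty(z)z^\nu$ near $0$, with
$h_0$ and $h_\infty$ regular at $0$. For small $\epsilon\neq0$, set
$Y_\epsilon(z)=Y_0(z/\epsilon)\,\epsilon^\nu$. On a fixed small circle around $0$,
$$
Y_\infty Y_\epsilon^{-1}=h_\infty(z)\,h_0(\epsilon/z)^{-1}.
$$
The right side defines a holomorphic family of $\bG$-bundles on $\PP^1$. The bundle is
trivial for $\epsilon=0$, hence for small $\epsilon$. So
$Y_\infty Y_\epsilon^{-1}=S_-^{-1}S_+$, with $S_+$ holomorphic inside the circle and
$S_-$ holomorphic outside. The maps $S_+Y_\epsilon$ and $S_-Y_\infty$ glue to a
trivialization of
$$
(\epsilon^{-\nu}g_1,\lambda_1),\ (\epsilon^{-\nu}g_2,\lambda_2),\ (g_3,\lambda_3),\dots,(g_n,\lambda_n)
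$$
at the points $0,\epsilon,z_3,\dots,z_n$. This proves condition~\ref{m:fuchs}. The
existence of a trivialization is a Zariski open condition, so general points can be
used.
\end{proof}

\section{Applications}

\subsection{Application to homomorphisms}

\begin{proof}[Proof of Theorem~\ref{th:transfer}]
Adding trivial factors, we may assume $n\geq3$. Let $H$ be simply laced and reductive.
The module $\bigotimes V_{H^\vee}(\lambda_i)$ has a non-zero invariant if and only if
the components of the $\lambda_i$ in the center of ${\rm Lie}(H)$ have sum zero and,
for each simple factor, the corresponding tensor product has a non-zero invariant.

Apply Theorem~\ref{th:main} to each simple factor, with the same general points. The
above condition then means that there is a system~\eqref{eq:fuchs} in ${\rm Lie}(H)$,
with residues conjugate to the $\lambda_i$, whose monodromy in the adjoint group is
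trivial. Since the $\lambda_i$ are one parameter subgroups of $H$, the normal form in
the proof of Lemma~\ref{lem:fuchs} shows that the local monodromies in $H$ are
unipotent. So the monodromy is trivial in the adjoint group if and only if it is
trivial in $H$.

Now $\phi$ carries such a system for $H_1$ to such a system for $H_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
For $l\neq m$, the vectors $\beta_l\pm\beta_m$ have square length $4$, so they are not
roots. Hence $\bG$ has a connected reductive subgroup $H_1$ of maximal rank with roots
$\pm\beta_l$. The group $H_1^\vee$ has character lattice $P$ and roots $\pm\beta_l$.
By the Clebsch--Gordan rule, $V_{H_1^\vee}(\lambda+\mu-\sum k_l\beta_l)$ occurs in
$V_{H_1^\vee}(\lambda)\otimes V_{H_1^\vee}(\mu)$. Apply Theorem~\ref{th:transfer} to the
inclusion of $H_1$ in $\bG$, whose dual group is $G$.
\end{proof}

\subsection{Application to symmetric and exterior squares}

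\begin{proof}[Proof of Theorem~\ref{th:square}]
Take $(z_1,z_2,z_3)=(1,-1,0)$, and let $c$ be the class of $\lambda$ in $P/Q$. Define
$\sigma=(-1)^{\sd-|\lambda|^2/2}$ on $L_c$ and $\sigma'=(-1)^{\sd-2|\lambda|^2}$ on
$L_{-2c}$. Both operators conjugate $xt^m$ to $(-1)^mxt^m$. The involution
$z\mapsto-z$ preserves $\gout$, exchanges $z_1$ and $z_2$, and changes the sign of the
local coordinates. So
$$
u_1\otimes u_2\otimes u_3\longmapsto\Psi(\sigma u_2\otimes\sigma u_1\otimes\sigma'u_3)
$$
is $\gout$-invariant, hence proportional to $\Psi$. The two forms agree on
$v_\lambda\otimes v_\lambda\otimes v_{-2\lambda}$, where they do not vanish by
\eqref{eq:prv}. So they are equal.

Set $\beta=2\lambda-\nu\in Q$. The operator $\sigma$ is the identity on $V(\lambda)$.
On $V(-\nu)$, the exponent defining $\sigma'$ is
$\frac12|\nu|^2-2|\lambda|^2=\frac12|\beta|^2-2(\lambda,\beta)$. Thus exchanging the
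first two factors multiplies the restriction of $\Psi$ to
$V(\lambda)\otimes V(\lambda)\otimes V(-\nu)$ by $(-1)^{|\beta|^2/2}$. This restriction
is non-zero by Theorem~\ref{th:three}, and the theorem follows.
\end{proof}

\subsection{Application to the set of components}

We will see that $\Sigma$ is, up to a sign and a translation, the set of non-zero
extremal coordinates of a single point of an infinite dimensional flag variety. The
argument of Gelfand and Serganova \cite{GS} then applies.

We recall some facts on loop groups (see \cite{Ku02,PS}). The group $G((t))$ acts
projectively on $L_0$. For $\eta\in Q$, the element $t^{-\eta}$ permutes the weight
spaces of $\lt\oplus\CC\sd$ and maps $\CC v_0$ to $\CC v_\eta$. Let $v_\eta^*$ be the
coordinate along $v_\eta$. The line $\CC v_0^*$ is stable under $G[t^{-1}]$, and
$v_0^*(gv_0)\neq0$ if and only if $g\in G[t^{-1}]\,G[[t]]$. An alcove $\mathfrak a$
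determines an Iwahori subgroup $I_{\mathfrak a}$. Its Lie algebra is topologically
spanned by $\lt[[t]]$ and the $e_\alpha t^m$ such that $m+(\alpha,x)>0$ on
$\mathfrak a$. The Birkhoff decomposition reads
$$
G((t))=\bigcup_{\eta\in Q}G[t^{-1}]\,t^\eta\,I_{\mathfrak a}.
$$

\begin{proof}[Proof of Theorem~\ref{th:alcove}]
Choose general points $z_1,\dots,z_{n+1}$ and general elements $g_1,\dots,g_n$ of $G$.
Since $\Sigma$ is finite, Theorem~\ref{th:main} and Section~\ref{sec:setting} show that
a weight $\gamma$ lies in $-\Sigma$ if and only if
$$
(g_1,\lambda_1),\dots,(g_n,\lambda_n),(1,\gamma)
$$
has a trivialization.

Fix $\gamma_0\in-\Sigma$, with trivialization $Y$. Set $t=t_{n+1}$ and write
$Y=ht^{\gamma_0}$, where we lift $h$ to $G[[t]]$. For $\eta\in Q$, the trivializations
for $\gamma_0+\eta$ are the maps $SY$ with $S\in\bG[t^{-1}]$ and
$Sht^{-\eta}\in\bG[[t]]$. Therefore
$$
\gamma_0+\eta\in-\Sigma\iff ht^{-\eta}\in G[t^{-1}]\,G[[t]]\iff v_0^*(hv_\eta)\neq0.
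$$
Let $\Sigma'\subset Q$ be the set of these $\eta$. Negation and translations by $P$
permute the alcoves, so it is enough to prove the theorem for $\Sigma'$.

Let $\mathfrak a$ be an alcove. Write $h=St^{\eta_0}b$, with $S\in G[t^{-1}]$ and
$b\in I_{\mathfrak a}$. Then $\eta\in\Sigma'$ if and only if
$v^*_{\eta_0}(bv_\eta)\neq0$. For $x\in\mathfrak a$, the operator $\sd-x$ has eigenvalue
$\frac12|\eta-x|^2-\frac12|x|^2$ on $v_\eta$, and $e_\alpha t^m$ lowers its eigenvalues
by $m+(\alpha,x)$. So $bv_\eta$ is a non-zero multiple of $v_\eta$ plus eigenvectors
with smaller eigenvalues. It follows that $\eta_0\in\Sigma'$, and that
$|\eta-x|>|\eta_0-x|$ for every other $\eta\in\Sigma'$. As $\eta_0$ depends only on
$\mathfrak a$, the theorem is proved.
\end{proof}

The nearest points of two adjacent alcoves are equidistant from every point of the
common wall. So they are equal or exchanged by the reflection in that wall. The
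nearest point of a dominant alcove is dominant, and every dominant element of $\Sigma$
is the nearest point of some dominant alcove. Following a gallery of dominant alcoves,
we obtain the chains announced in the introduction.

\subsection{Examples}

{\bf 4.4.1} --- Let $G={\rm SL}_2$, let $\lambda$ and $\mu$ be the positive integers $a$
and $b$, and let $\beta=\alpha$. The residue is the coefficient of $x^{-1}$ in
$x^{-b}(1-x)^{-a}$, namely $\binom{a+b-2}{a-1}$. Here $\La(\beta)=\PP^{b-1}$, the map
$\pi$ is the Segre embedding of $\PP^{a-1}\times\PP^{b-1}$, and the residue is its
degree.

\bigskip\noindent
{\bf 4.4.2} --- Let $h\in\lt$ be the neutral element of any $\mathfrak{sl}_2$-triple in
$\lg$, viewed as a weight. Theorem~\ref{th:transfer}, applied to ${\rm SL}_2\to\bG$,
shows that $V(ch)$ occurs in $V(ah)\otimes V(bh)$ for all non-negative integers $a,b,c$
that satisfy the triangle inequalities.

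\bigskip\noindent
{\bf 4.4.3} --- In type $E_8$, the weight lattice is even, and the parity in
Theorem~\ref{th:square} is that of $\frac12|\nu|^2$. It does not depend on $\lambda$. For
instance, whenever the module of dimension $3875$ occurs in the tensor square of an
irreducible module, it occurs in the symmetric square. Whenever the module of
dimension $30380$ occurs, it occurs in the exterior square.

\bigskip\noindent
{\bf 4.4.4} --- The simply laced assumption cannot be removed. We use an example from
\cite{MPR}. Let $H_2={\rm SO}_5$, so that $H_2^\vee={\rm Sp}_4$, and let $\lambda$ be the
highest weight of the five dimensional ${\rm Sp}_4$-module $V$. It is a short root of
${\rm Sp}_4$, hence a coroot of $H_2$. The corresponding homomorphism
${\rm SL}_2\to H_2$ and Theorem~\ref{th:main} for ${\rm SL}_2$ give a Fuchsian system with
trivial monodromy and three residues conjugate to $\lambda$. But the components of
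$V\otimes V$ have dimensions $1$, $10$ and $14$, so $V^{\otimes3}$ has no non-zero
invariant.

\end{document}
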